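\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\ve}{\epsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\length}{length}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
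\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Traveling Salesman Theorem for parametrized surfaces]
{An Analyst's Traveling Salesman Theorem for parametrized surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jones' Traveling Salesman Theorem computes, from a sum of $\beta$-numbers, the length of the shortest curve through a set. Azzam and Schul bounded a $d$-dimensional version of this sum, for lower content regular sets, by the Hausdorff measure plus an error term.

We show that for every compact $E\subseteq\R^n$ their upper bound is comparable to the least value of $\int\sup_y(|f(x)-f(y)|/|x-y|)^d\,dx$ among maps $f:[0,1]^d\to\R^n$ whose image contains $E$, and that this number dominates the $\beta$-sum. This gives both halves of Jones' theorem in every dimension, with images of a cube in the role of curves. It follows that the Azzam--Schul inequality needs no lower content regularity, that it persists when a Lipschitz map is applied to the set on its left side, and that every $L$-Lipschitz image of $[0,1]^d$ has $\beta$-sum at most $CL^d$, with no error term. The main new tool is a parity argument that counts the scales and locations at which the image of a map degenerates.
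\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Our model is the following theorem. Here $\Delta$ is the family of dyadic cubes in $\R^n$, $\ell(Q)$ is the side length of $Q$, and $\beta_{E,\infty}(3Q)\diam (3Q)$ is the width of the thinnest tube about a line that contains $E\cap3Q$.

\begin{theorem}[Jones \cite{Jon90}, Okikiolu \cite{Oki92}]\label{t:jones}
The length of the shortest curve containing a set $E\subseteq\R^n$ is comparable to $\diam E+\sum_{Q\in\Delta}\beta_{E,\infty}(3Q)^2\ell(Q)$.
\end{theorem}

Fix integers $1\le d<n$. For a ball or cube $B$, put $r_B=\frac12\diam B$. Azzam and Schul \cite{AS18} introduced the numbers
\[
\beta_E^{d,p}(B)=\inf_P\Big(\frac1{r_B^d}\int_0^1\cH^d_\infty(\{y\in E\cap B:\dist(y,P)>tr_B\})\,t^{p-1}dt\Big)^{1/p},
\]
where $P$ runs over affine $d$-planes and $\cH^d_\infty$ is Hausdorff content. Bilateral flatness is measured by $\vartheta_E(B)=\inf_Pd_B(E,P)$, where
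\[
d_B(E,F)=r_B^{-1}\max\Big\{\sup_{y\in E\cap B}\dist(y,F),\ \sup_{y\in F\cap B}\dist(y,E)\Big\}.
\]
For compact $E$, let $\Delta(E)$ consist of the $Q\in\Delta$ that meet $E$ and have $\ell(Q)\le\diam E$. Set
\begin{align*}
\cJ^{p,C_0}(E)&=(\diam E)^d+\sum_{Q\in\Delta(E)}\beta_E^{d,p}(C_0Q)^2\ell(Q)^d,\\
\Theta^\ve(E)&=\sum\{\ell(Q)^d:Q\in\Delta(E),\ \vartheta_E(3Q)\ge\ve\}.
\end{align*}
We always assume $C_0>1$ and $1\le p<p(d)$, where $p(d)=2d/(d-2)$ for $d>2$ and $p(d)=\infty$ otherwise. The set $E$ is \emph{$(c,d)$-lower content regular} if $\cH^d_\infty(E\cap B(y,r))\ge cr^d$ whenever $y\in E$ and $0<r\le\diam E$. For a compact set taken as a whole, the theorems of \cite{AS18} read as follows.

\begin{theorem}[Azzam, Schul]\label{t:AS}
Let $E\subseteq\R^n$ be compact and $(c,d)$-lower content regular. For all sufficiently small $\ve>0$,
\begin{equation}\label{e:AS1}
\cJ^{p,C_0}(E)\lec\cH^d(E)+\Theta^\ve(E),
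\end{equation}
and for all $\ve>0$,
\begin{equation}\label{e:AS2}
\cH^d(E)+\Theta^\ve(E)\lec\cJ^{p,C_0}(E).
\end{equation}
The constants depend on $n,c,p,C_0$ and $\ve$.
\end{theorem}

Unlike Theorem \ref{t:jones}, this statement has a hypothesis on $E$ and an error term, and nothing in it plays the part of the curve. Several papers have addressed these points. Azzam and Villa \cite{AV21} replaced $\Theta^\ve$ by other error terms. The error term can be dropped for topologically stable surfaces (Villa \cite{Vil}) and for sets with plenty of big projections (D\k{a}browski and Villa \cite{DV}, building on Orponen \cite{Orp21}). Hyde \cite{HydH} proved Theorem \ref{t:AS} in Hilbert space, and repaired one lemma of the original proof. In \cite{HydG} he defined modified $\beta$-numbers suited to arbitrary sets. His work and \cite{Vil} show that a set with finite sum lies in a topologically stable surface of comparable measure. That is the closest earlier analogue of Theorem \ref{t:jones}.

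Topological stability is a nondegeneracy condition imposed at every point and scale. A stable surface does not come with a parametrization, and a Lipschitz image of a cube need not be stable, or even lower content regular. Whether the sets in this theory can be parametrized is singled out as a major open problem in the introduction of \cite{DV}. For Ahlfors regular sets satisfying a Carleson condition, David and Semmes \cite{DS91} obtained parametrizations in a larger Euclidean space, by maps controlled by an $A_1$ weight.

\subsection{Main Results}

We use the following class of maps.

\begin{definition}
For a continuous $f:[0,1]^d\to\R^n$, let
\[
Nf(x)=\sup_{y\ne x}\frac{|f(x)-f(y)|}{|x-y|},\qquad \cE(f)=\int_{[0,1]^d}(Nf)^d.
\]
For $E\subseteq\R^n$, let $\cL^d(E)=\inf\{\cE(f):E\subseteq f([0,1]^d)\}$.
\end{definition}

Clearly $\cE(f)\le\Lip(f)^d$. When $d=1$, $\cE(f)$ is at least the length of $f$, so parametrizing at constant speed shows that $\cL^1(E)$ is exactly the length of the shortest curve through $E$.

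Our main result assumes nothing about the injectivity or the rank of $f$, nor about the density of $E$.

\begin{maintheorem}\label{t:I}
Let $f:[0,1]^d\to\R^n$ be continuous, let $E\subseteq f([0,1]^d)$ be compact, and let $0<\ve\le1$. Then
\[
\cJ^{p,C_0}(E)+\cH^d(E)+\Theta^\ve(E)\lec_{n,p,C_0,\ve}\cE(f).
\]
\end{maintheorem}

The converse produces the map.

\begin{maintheorem}\label{t:II}
There is $\ve_0=\ve_0(n)>0$ such that, for every compact $E\subseteq\R^n$ and $0<\ve\le\ve_0$,
\[
\cL^d(E)\lec_n\cH^d(E)+\Theta^\ve(E).
\]
\end{maintheorem}

A Lipschitz map $\psi$ on $E$ extends to $\R^n$ with the same constant, and $\cE(\psi\circ f)\le\Lip(\psi)^d\cE(f)$. The two theorems therefore strengthen \eqref{e:AS1} as follows.

\begin{maincor}\label{c:III}
Let $E\subseteq\R^n$ be any compact set, $0<\ve\le\ve_0$, and $\psi:E\to\R^m$ a Lipschitz map, $m>d$. Then
\[
\cJ^{p,C_0}(\psi(E))+\Theta^\ve(\psi(E))\lec_{n,m,p,C_0,\ve}\Lip(\psi)^d\big(\cH^d(E)+\Theta^\ve(E)\big).
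\]
\end{maincor}

When $\psi$ is the identity, this is \eqref{e:AS1} without lower content regularity. Inequality \eqref{e:AS2} cannot hold for all sets, since $\beta_E^{d,p}$ vanishes on finite sets. Hyde's modified sum $\widetilde\cJ^{p,C_0}(E)$, recalled in Section \ref{s:known}, was designed to correct this. With it we obtain the full analogue of Theorem \ref{t:jones}.

\begin{maincor}\label{c:IV}
Let $C_0\ge10^5$ and $0<\ve\le\ve_0$. For every compact $E\subseteq\R^n$,
\[
\cL^d(E)\sim\cH^d(E)+\Theta^\ve(E)\sim\widetilde\cJ^{p,C_0}(E),
\]
with constants depending on $n,p,C_0,\ve$. If $E$ is $(c,d)$-lower content regular, these are also comparable to $\cJ^{p,C_0}(E)$, with constants depending on $c$ as well.
\end{maincor}

\begin{remark}
Our proofs use Theorem \ref{t:AS} and \cite{AV21}, and do not reprove them. Our constants depend on $n$. We do not know whether Theorem \ref{t:I} holds in Hilbert space.
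\end{remark}

\subsection{Examples and motivation for $\cE$}

One would like to take $f$ Lipschitz in Theorem \ref{t:II}, or to ask less of $Nf$ in Theorem \ref{t:I}. The first is impossible when $d\ge2$, and the second already fails for weak $L^d$.

Let $\theta=2^{-n/d}<\frac12$ and let $1=a_0\ge a_1\ge\dots>0$. Starting from $[0,1]^n$, replace each cube of generation $k$ by the $2^n$ cubes of side $r_{k+1}=a_{k+1}\theta^{k+1}$ in its corners. Let $E$ be the resulting Cantor set.

\begin{example}
Let $d\ge2$ and $a_k=1/(k+1)$. Then $\cH^d(E)=0$ and $\sum_{Q\in\Delta(E)}\ell(Q)^d\lec\sum a_k^d<\infty$, so $\cL^d(E)<\infty$. However, $E$ lies in no Lipschitz image of $[0,1]^d$. An example of this kind is due to Alberti and Cs\"ornyei, as reported in \cite[Section 1]{BS25}. We include a proof.

Suppose $f$ is $L$-Lipschitz and covers $E$. Put $\delta_k=(1-2\theta)r_k/(2L)$. For a cube $T$ of generation $k$, let $U_T\subseteq\R^d$ be the open $\delta_k$-neighborhood of $f^{-1}(E\cap T)$, and let $m_k=\min_T|U_T|$. The sets belonging to the children of $T$ are disjoint, and $U_T$ contains the $\delta_k/2$-neighborhood of their union. By the Brunn--Minkowski inequality, $m_k^{1/d}\ge\theta^{-1}m_{k+1}^{1/d}+c\delta_k$. Multiplying by $\theta^{-k}$ and summing gives $m_0^{1/d}\gec L^{-1}\sum a_k=\infty$, which is absurd.
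\end{example}

\begin{example}
Let $a_k=1$. For $Q\in\Delta(E)$, the set $E\cap3Q$ contains the vertices of an $n$-cube of side comparable to $\ell(Q)$. So for small $\ve$ every scale contributes a fixed amount to $\Theta^\ve(E)$, and $\Theta^\ve(E)=\infty$.

Choose $2^n$ disjoint closed cubes of side $\kappa<\theta$ in the interior of the middle half of $[0,1]^d$. Take a Lipschitz map that sends them to the centers of the cubes of generation one, and sends the complement of the middle half to the center of $[0,1]^n$. Apply Lemma \ref{l:glue} below to the rescaled copies of this map. We get $f$ covering $E$ such that, for each $k$, $Nf\lec(\theta/\kappa)^k$ off a set of measure $(\theta/\kappa)^{-kd}$. Thus $Nf\in L^{d,\infty}$.
\end{example}

\subsection{When the error term disappears}

Theorem \ref{t:I} contains the direct analogue of Jones' estimate for curves: for every Lipschitz $f:[0,1]^d\to\R^n$,
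\begin{equation}\label{e:lip}
\cJ^{p,C_0}\big(f([0,1]^d)\big)+\Theta^\ve\big(f([0,1]^d)\big)\lec\Lip(f)^d.
\end{equation}
To our knowledge this is new for every $d\ge2$. By Morrey's inequality and the maximal theorem, $\Lip(f)$ may be replaced by $\|\nabla f\|_{L^q}$ for continuous $f\in W^{1,q}$ with $q>d$.

Azzam and Schul ask in \cite[Section 1.4]{AS18} which sets have their error term dominated by their measure. For the global inequality, Corollary \ref{c:IV} gives a necessary and sufficient condition: $\Theta^\ve(E)\lec\cH^d(E)$ exactly when $E$ is covered by a map with $\cE(f)\lec\cH^d(E)$.

\subsection{Outline of the paper}

Section \ref{s:prelim} lists notation and the results we quote. Section \ref{s:reduce} states four propositions, deduces the main results from them, and sketches the principal argument. The first proposition is proved in Sections \ref{s:thin} and \ref{s:planes}, the next two in Section \ref{s:stars}, and the last in Section \ref{s:param}. Two counting lemmas are proved in the Appendix.

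\subsection{Constants}

\begin{itemize}
\item $c_1=8^{-n}/2$: the threshold for thin cubes (Definition \ref{d:thin}).
\item $c_2=c_2(n)\le1$: a lower bound for content, fixed in Lemma \ref{l:regular}.
\item $A=100\cdot2^n\sqrt n$: the size of the stars in Section \ref{s:reduce}.
\item $\eta$: a flatness parameter, determined by Proposition \ref{p:complete}.
\item $K=K(n,\eta)$: a ratio of scales, fixed in Lemma \ref{l:regular}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

All implicit constants may depend on $n$. Balls are closed, and $B(X,r)$ is the closed $r$-neighborhood of a set $X$. For a cube $Q$, $\lambda Q$ is the concentric cube of side $\lambda\ell(Q)$. A \emph{dyadic number} is an integer power of $2$. Contents are defined with $\sum(\diam U_i)^d$, so a $d$-disc of radius $r$ has content $(2r)^d$. Our theorems are trivial for a single point, so we assume $\diam E>0$ and let $\ell_E$ be the dyadic number with $\ell_E\le\diam E<2\ell_E$.

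\subsection{Results on lower content regular sets}\label{s:known}

By Theorem \ref{t:AS}, for a lower content regular $F$ the sums $\cJ^{p,C_0}(F)$ are all comparable. We write $\cJ(F)=\cJ^{1,3}(F)$.

The papers we quote use the Christ--David cubes $\cD$ of $F$; see \cite[Section 2.3]{AS18}. These form nested partitions of $F$, with a fixed ratio between successive side lengths. Each $Q\in\cD$ has a center $x_Q$ with
\[
F\cap B(x_Q,\ell(Q)/1000)\subseteq Q\subseteq B_Q:=B(x_Q,\ell(Q)).
\]
A compact $F$ is itself a cube, of side comparable to $\diam F$. Each ball $CB_Q$ lies in $C_0R$ for some $R\in\Delta$ of comparable size that meets $F$, and conversely. So the sums below may be taken over either family, up to a term $O((\diam F)^d)$ and a change of thresholds.

\begin{theorem}[Azzam, Villa {\cite[Theorem 1.4]{AV21}}]\label{t:AV}
Let $F$ be compact and $(c,d)$-lower content regular. There is $\ve_1=\ve_1(n,c)>0$ such that
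\[
\cJ(F)\lec_c(\diam F)^d+\cH^d(F)+\sum_R\ell(R)^d,
\]
where the sum is over those $R\in\Delta(F)$ with $d_{3R}(F,U)\ge\ve_1$ for every union $U$ of $d$-planes.
\end{theorem}

The next result rests on the parametrization theorem of David and Toro \cite{DT12}.

\begin{theorem}[{\cite[Section 11]{AS18}}; see also \cite{HydH}]\label{t:corona}
Let $F$ be $(c,d)$-lower content regular and $Q_0\in\cD$. Put
\[
\beta(Q_0)=\ell(Q_0)^d+\sum_{Q\subseteq Q_0}\beta_F^{d,1}(10^5B_Q)^2\ell(Q)^d.
\]
The cubes $Q\subseteq Q_0$ can be partitioned into families $S$ such that, with $L=L(n,c)$:
\begin{enumerate}
\item each $S$ has a top cube $Q(S)$, and contains every cube lying between $Q(S)$ and a member of $S$;
\item for each $S$ there is an $L$-bi-Lipschitz $g_S:\R^d\to\R^n$ with $\dist(Q,g_S(\R^d))\le L\ell(Q)$ for all $Q\in S$;
\item $\sum_S\ell(Q(S))^d\le L\beta(Q_0)$.
\end{enumerate}
\end{theorem}

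Hyde's sum is needed only for Corollary \ref{c:IV}. Call a cover of $E\cap B$ by balls $B'$ of bounded radii admissible if the following holds for all $y\in E\cap B$ and $0<r<r_B$. The sum of $r_{B'}^d$ over the $B'$ that meet $E\cap B\cap B(y,r)$ is at least $\kappa_1r^d$, and its part with $r_{B'}\le r$ is at most $\kappa_2r^d$. Here $\kappa_1,\kappa_2$ are the constants fixed in \cite[Section 2]{HydG}; we need only that $\kappa_1<64^{-d}$. The restricted content of $X\subseteq E\cap B$ is the infimum of $\sum_{B'\cap X\ne\emptyset}r_{B'}^d$ over admissible covers. Using it in place of $\cH^d_\infty$ defines $\widetilde\beta_E^{d,p}(B)$. Regard $E$ as a Christ--David cube of side comparable to $\diam E$, and put
\[
\widetilde\cJ^{p,C_0}(E)=(\diam E)^d+\sum_{Q\subseteq E}\widetilde\beta^{d,p}_E(C_0B_Q)^2\ell(Q)^d.
\]

\begin{theorem}[Hyde {\cite[Section 1.3]{HydG}}]\label{t:hyde}
Let $E$ be compact and $C_0\ge10^5$.
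\begin{enumerate}
\item If $F\supseteq E$ is compact and $(\kappa_1,d)$-lower content regular, then $\widetilde\cJ^{p,C_0}(E)\lec_{p,C_0}\cJ(F)$.
\item Some $(\kappa_1,d)$-lower content regular set has a Christ--David cube $Q_0\supseteq E$ with $\beta(Q_0)\lec_{p,C_0}\widetilde\cJ^{p,C_0}(E)$.
\end{enumerate}
\end{theorem}

\subsection{Integral geometry}

Grassmannians carry their invariant probability measures. On the affine planes of codimension $j$ in $\R^n$ we use the measure
\[
\mu_j(\cW)=\int_{G(n,j)}|\{z\in u:z+u^\perp\in\cW\}|\,du.
\]
Thus $\mu_0$ is a unit mass at $\R^n$. For $W$ of codimension $d-1$, let $\nu_W$ be the analogue of $\mu_1$ for hyperplanes of $W$. Fubini's theorem and the uniqueness of the invariant measure give
\begin{equation}\label{e:flag}
\mu_d=\int\nu_W\,d\mu_{d-1}(W).
\end{equation}
We put $\Fav(X)=\mu_d(\{H:H\cap X\ne\emptyset\})$, so that $\Fav(X)\lec\cH^d_\infty(X)$.

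The next two lemmas are proved in the Appendix. In both, $K\ge1$.

\begin{lemma}\label{l:pairs}
If $Z\subseteq\R^n$ is finite, the number of $Q\in\Delta$ with $\diam(Z\cap KQ)\ge\ell(Q)/K$ is $\lec_K\#Z$.
\end{lemma}

Let $\gamma$ be a closed Lipschitz curve, with image $\Gamma$, in a plane $W$ of codimension $d-1$. We call $\gamma$ \emph{$K$-bent} at $Q\in\Delta$ if $\diam\Gamma\ge\ell(Q)/K$ and there is $z\in\Gamma\cap KQ$ such that no line $L\subseteq W$ through $z$ satisfies
\[
L\cap B(z,K\ell(Q))\subseteq B(\Gamma,\ell(Q)/K).
\]

\begin{lemma}\label{l:bent}
$\sum\{\ell(Q):\gamma\text{ is $K$-bent at }Q\}\lec_K\length(\gamma)$.
\end{lemma}

\section{Reduction to four propositions}\label{s:reduce}

\subsection{Statements}

\begin{definition}
Let $E$ be compact, $Q\in\Delta$ and $\eta>0$. We call $Q$ \emph{$\eta$-planar} if through each $y\in E\cap Q$ there is a $d$-plane $P$ with
\begin{equation}\label{e:planar}
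P\cap B(y,\ell(Q))\subseteq B(E,\eta\ell(Q)).
\end{equation}
We call $Q$ \emph{$\eta$-good} if, in addition, each $y\in E\cap Q$ satisfies
\begin{equation}\label{e:content}
\cH^d_\infty(E\cap B(y,\ell(Q)))\ge c_2\ell(Q)^d.
\end{equation}
\end{definition}

Most of our work goes into the first proposition.

\begin{proposition}\label{p:good}
Let $\cE(f)<\infty$ and $\eta>0$. There is a compact $\Sigma\supseteq f([0,1]^d)$ with
\[
(\diam\Sigma)^d+\cH^d(\Sigma)+\sum\{\ell(Q)^d:Q\in\Delta(\Sigma)\text{ is not $\eta$-good for }\Sigma\}\lec_\eta\cE(f).
\]
\end{proposition}

The \emph{star} $X(e,r)$ is the union of the closed $d$-discs of center $e$ and radius $r$ parallel to the coordinate $d$-planes. For $Q\in\Delta(E)$, let $Y_Q$ be a maximal $\ell(Q)/8$-separated subset of $E\cap3Q$. For $\cB\subseteq\Delta(E)$, put
\[
\|\cB\|=\sum_{Q\in\cB}\ell(Q)^d,\qquad E_\cB=E\cup\bigcup_{Q\in\cB}\bigcup_{e\in Y_Q}X(e,A\ell(Q)).
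\]
Only finitely many of these stars exceed any given size, so $E_\cB$ is compact. Also
\begin{equation}\label{e:measEB}
\cH^d(E_\cB)\lec\cH^d(E)+\|\cB\|.
\end{equation}

\begin{proposition}\label{p:complete}
For $0<c\le1$ there is $\eta=\eta(n,c)>0$ with the following property. Suppose that $\cB\subseteq\Delta(E)$ contains every cube of $\Delta(E)$ that has side $\ell_E$ or is not $\eta$-planar, and that
\begin{equation}\label{e:lowerB}
\cH^d_\infty(E_\cB\cap B(y,r))\ge cr^d\quad\text{for all $y\in E$ and dyadic $r\le\ell_E$.}
\end{equation}
Then $E_\cB$ is $(8^{-d}c,d)$-lower content regular and $\cJ(E_\cB)\lec_c\cH^d(E)+\|\cB\|$.
\end{proposition}

\begin{proposition}\label{p:reif}
Suppose $\delta:=\frac32\sqrt n\,\ve\le10^{-3}$, and let $\cB=\{Q\in\Delta(E):\vartheta_E(3Q)\ge\ve\}$. Then every cube of $\Delta(E)\setminus\cB$ is $4\delta$-planar, and \eqref{e:lowerB} holds with $c=8^{-d}$.
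\end{proposition}

\begin{proposition}\label{p:param}
In the setting of Theorem \ref{t:corona}, $\cL^d(Q_0)\lec_c\beta(Q_0)$. In particular, $\cL^d(F)\lec_c\cJ(F)$ if $F$ is compact.
\end{proposition}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:I}]
We may assume $0<\cE(f)<\infty$. Take $\eta=\eta(n,c_2)$ from Proposition \ref{p:complete} and $\Sigma$ from Proposition \ref{p:good}. Let $\cB$ consist of the cubes of $\Delta(\Sigma)$ that have side $\ell_\Sigma$ or are not $\eta$-good, and put $F=\Sigma_\cB$.

Let $y\in\Sigma\cap Q$ with $Q\in\Delta(\Sigma)$. If $Q\in\cB$, then $F\cap B(y,\ell(Q))$ contains a $d$-disc of radius $\ell(Q)/2$. Otherwise \eqref{e:content} holds for $\Sigma$. So \eqref{e:lowerB} holds with $c=c_2$. Hence $F$ is lower content regular and $\cJ(F)\lec\cE(f)$. Since $E\subseteq F$, Theorem \ref{t:AS} gives
\[
\cJ^{p,C_0}(E)+\cH^d(E)\le\cJ^{p,C_0}(F)+\cH^d(F)\lec\cE(f),\qquad\Theta^{\ve/2}(F)\lec\cE(f).
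\]

It remains to sum over the $Q\in\Delta(E)$ with $\vartheta_E(3Q)\ge\ve$ and $\vartheta_F(3Q)<\ve/2$. Put $r=r_{3Q}$ and choose $P$ with $d_{3Q}(F,P)<\ve/2$. As $E\subseteq F$, some point of $P\cap3Q$ is at distance at least $3\ve r/4$ from $E$. So there is $z_Q\in F$ with $\dist(z_Q,E)\ge\ve r/4$ and $\dist(z_Q,E\cap Q)\le3r$. Every point of $B(z_Q,\ve r/8)$ is at distance $\sim_\ve\ell(Q)$ from $E$ and $\lec\ell(Q)$ from $Q$. These balls therefore have bounded overlap. Each meets $F$ in measure $\gec_\ve\ell(Q)^d$, so the sum is $\lec_\ve\cH^d(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:II}]
Choose $\ve_0$ so that $\ve\le\ve_0$ gives $\delta\le10^{-3}$ and $4\delta\le\eta(n,8^{-d})$. Let $\cB$ be as in Proposition \ref{p:reif}, so $\|\cB\|=\Theta^\ve(E)$. By \eqref{e:lowerB} with $r=\ell_E$ and \eqref{e:measEB}, we have $\ell_E^d\lec\cH^d(E)+\Theta^\ve(E)$. We may thus add the cubes of side $\ell_E$ to $\cB$. Proposition \ref{p:complete} then gives a compact $(64^{-d},d)$-lower content regular set $F\supseteq E$ with
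\begin{equation}\label{e:F}
\cJ(F)\lec\cH^d(E)+\Theta^\ve(E).
\end{equation}
Now apply Proposition \ref{p:param} to $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:IV}]
The first comparison is Theorems \ref{t:I} and \ref{t:II}. Theorem \ref{t:hyde}(1) and \eqref{e:F} give $\widetilde\cJ^{p,C_0}(E)\lec\cH^d(E)+\Theta^\ve(E)$. Theorem \ref{t:hyde}(2) and Proposition \ref{p:param} give $\cL^d(E)\lec\widetilde\cJ^{p,C_0}(E)$. The last assertion follows from Theorem \ref{t:I} and Proposition \ref{p:param}.
\end{proof}

\subsection{Sketch of the proof of Proposition \ref{p:good}}

Affine approximation of $f$ says little about its image where the approximating maps are nearly singular. We slice instead. For smooth $f$, a generic plane of codimension $d-1$ meets the image in closed curves, whose lengths are controlled on average by $\int|\nabla f|^d$.

The key step is to show that, outside a summable family of cubes, many of these curves are long near every point of the image. Suppose that all the curves meeting the faces of a random cube $T$ are short. Zoom in on a preimage of a central point of $T$ by bisecting boxes. At some step the faces of the box first meet the faces of $T$ an odd number of times. This produces two points in one fiber of a map $(x_I,f_J)$, made of $d-j$ coordinates of $x$ and $j$ coordinates of $f$, where $1\le j\le d-1$. The area formula counts such events. Those for which $T$ is $t$ times larger than the box cost $t^{d-j}\int_{\{Nf\gec t\}}|\nabla f|^j$. Because $j<d$, the sum over $t$ is geometric, and this is where $\cE(f)$ comes from.

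Long curves are nearly straight at most scales. A compactness argument turns the resulting supply of lines into planes.

Counting multiple intersections with random lines or planes to detect flatness is an idea found in \cite{CKN11} and \cite{Orp21}. The stars come from \cite[Chapter II.2]{DS93}. Adding planar pieces at bad cubes and then applying Theorem \ref{t:AV} follows \cite{HydG}. Inserting shrunken copies of parametrizations, as in Section \ref{s:param}, goes back to \cite{DS91}.

\section{The parity argument}\label{s:thin}

In this section and up to Section \ref{s:limit}, $f:\R^d\to\R^n$ is smooth and equals a constant $y_0$ off a compact subset of $(0,1)^d$. We put $E=f(\R^d)$. We take the supremum in $Nf$ over all of $\R^d$, which does not change $Nf$ on $[0,1]^d$. The operator norm $|\nabla f|$ is at most $Nf$.

Let $d\ge2$. By Sard's theorem, the planes $W$ of codimension $d-1$ that miss $y_0$ and are transverse to $f$ form an open set of full measure. For such $W$, the set $f^{-1}(W)$ is a finite union of disjoint smooth circles. The restrictions of $f$ to these circles are the \emph{loops in $W$}. They vary continuously with $W$, so the sets of planes considered below are measurable. If $d=1$, then $W=\R^n$ and the only loop is $f|_{[0,1]}$. The coarea and area formulas give
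\begin{equation}\label{e:coarea}
\int\sum_{\gamma\text{ loop in }W}\length(\gamma)\,d\mu_{d-1}(W)\le\cE(f),\qquad\int\#(E\cap H)\,d\mu_d(H)\le\cE(f).
\end{equation}

\begin{definition}\label{d:thin}
Let $\cW(y,r)$ be the set of $W$ containing a loop whose image meets $B(y,\sqrt n\,r)$ and has diameter at least $r$. A cube $Q\in\Delta$ is \emph{thin} if some $y_Q\in E\cap Q$ satisfies
\[
\mu_{d-1}(\cW(y_Q,\ell(Q)))<c_1\ell(Q)^{d-1}.
\]
\end{definition}

The aim of this section is the following estimate.

\begin{proposition}\label{p:thin}
For every dyadic $\ell_0$,
\[
\sum\{\ell(Q)^d:Q\text{ is thin},\ \ell(Q)\le\ell_0\}\lec\ell_0^d+\cE(f).
\]
\end{proposition}

If $d=1$, thin cubes meet $E$ and have $\ell(Q)>\diam E$. There are boundedly many of each size, and the proposition follows. Assume for the rest of the section that $d\ge2$.

\subsection{Random grids}

Choose $O\in O(n)$, $a\in[0,4\ell_0)^n$ and $b\in(-2,0)^d$ independently and uniformly. The \emph{target cubes} are the sets $T=O(a+\overline Q)$ with $Q\in\Delta$ and $\ell(Q)\le\ell_0$. Let $\widehat T$ be the cube of the same grid that contains $T$ and has side $4\ell(T)$.

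The \emph{boxes} are the closed sets obtained from $R_0=b+[0,4]^d$ by repeated bisection, always in the first coordinate direction in which the box is longest. A box with longest side $s$ lies in a closed cube of side $s$ of the dyadic grid translated by $b$. The box and its two halves have their vertices in $b+\frac s2\Z^d$.

Faces are closed, and a box or cube counts as a face of itself. A \emph{facet} of a face is a subface of one dimension less. For a face $\tau$ of a target cube, $W_\tau$ is its affine hull. By Sard's theorem, almost surely the following holds for all $\tau$ of positive codimension: $y_0\notin W_\tau$, and the restriction of $f$ to the affine hull of any face of any box is transverse to $W_\tau$. We consider only such $O,a,b$.

Let $\tau$ have codimension $j\le d-1$. Faces of boxes of dimension less than $j$ miss $f^{-1}(W_\tau)$. If $\sigma$ is a $j$-dimensional face of a box, then
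\[
i(\sigma,\tau)=\#(\sigma\cap f^{-1}(\tau))
\]
is finite. The points counted lie in the relative interior of $\sigma$ and are mapped to the relative interior of $\tau$.

Now let $j\le d-2$ and let $\rho$ be a $(j+1)$-dimensional face of a box. The set $\rho\cap f^{-1}(\tau)$ is cut out of a smooth curve by the inequalities defining $\rho$ and $\tau$. By transversality, at most one of these is an equality at any point, and the curve crosses that constraint transversally. So the set is a compact $1$-manifold, and it has an even number of endpoints:
\begin{equation}\label{e:parity}
\sum_{\sigma\text{ facet of }\rho}i(\sigma,\tau)\equiv\sum_{\tau'\text{ facet of }\tau}i(\rho,\tau')\pmod2.
\end{equation}

\begin{definition}\label{d:marked}
A target cube $T$ of side $\ell$ is \emph{marked} if there exist $1\le j\le d-1$, a box $R$ with longest side $s$, a $j$-dimensional face $\sigma$ of $R$ or of a half of $R$, a face $\tau$ of $T$ of codimension $j$, and points $x_1,x_2$ in the relative interior of $\sigma$, such that:
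\begin{enumerate}[(a)]
\item $Nf\ge\ell/(8\sqrt d\,s)$ on $R$;
\item $f(x_1)$ and $f(x_2)$ lie in $W_\tau$ and in the interior of $\widehat T$;
\item either the hyperplane bisecting $R$ strictly separates $x_1$ from $x_2$, or $f(x_1)$ is in the relative interior of $\tau$ and $f(x_2)\notin\tau$.
\end{enumerate}
\end{definition}

\subsection{Short loops force a mark}

\begin{lemma}\label{l:mark}
Let $T$ be a target cube of side $\ell$ with $y_0\notin T$, $3T\subseteq\widehat T$ and $E\cap\frac12T\ne\emptyset$. Suppose that, for each face $\tau$ of $T$ of codimension $d-1$, every loop in $W_\tau$ whose image meets $\tau$ has an image of diameter less than $\ell$. Then $T$ is marked.
\end{lemma}

\begin{proof}
Throughout, $\tau$ denotes a face of $T$. If it has codimension $d-1$, let $\Gamma_\tau$ be the union of the circles of $f^{-1}(W_\tau)$ that meet $f^{-1}(\tau)$. By hypothesis $f(\Gamma_\tau)$ lies in the interior of $3T$, and hence of $\widehat T$.

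Call a box \emph{even} if both of the following hold:
\begin{itemize}
\item $i(\sigma,\tau)$ is even for all its faces $\sigma$ of dimension $j$ and all $\tau$ of codimension $j$, for $0\le j\le d-1$;
\item each of its facets meets each $\Gamma_\tau$ in an even number of points.
\end{itemize}
The case $j=0$ says that no vertex is mapped into $T$. The box $R_0$ is even, since $f=y_0$ on its boundary. Pick $x$ with $f(x)\in\frac12T$. Small boxes containing $x$ are not even. So there is an even box $R\ni x$ with a half $R'$ that is not even. Let $s$ be the longest side of $R$, and let $\Pi$ be the bisecting hyperplane.

A vertex $v$ of $R$ has $f(v)\notin T$. So for every $z\in R$,
\[
\ell/4\le|f(x)-f(v)|\le Nf(z)(|z-x|+|z-v|)\le2\sqrt d\,s\,Nf(z),
\]
which is (a). To get (b) and (c) we use the following observation.

\smallskip
$(*)$ \emph{Let $\tau$ have codimension $j\le d-1$. Let $G=f^{-1}(\tau)$, or let $j=d-1$ and $G=\Gamma_\tau$. If a $j$-dimensional face $\sigma'\not\subseteq\Pi$ of $R'$ meets $G$ in an odd number of points, then $T$ is marked.}
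\smallskip

Indeed, $\sigma'$ is not a face of $R$, because $R$ is even. So it is half of a face $\sigma$ of $R$, and $j\ge1$. Since $\#(\sigma\cap G)$ is even, the other half of $\sigma$ meets $G$ too. Take $x_1,x_2\in G$, one in each half.

There are now three cases.

\emph{Case 1: some facet of $R'$ meets some $\Gamma_\tau$ in an odd number of points.} A union of circles crosses $\partial R'$ an even number of times, so at least two facets have this property. One of them is not contained in $\Pi$, and $(*)$ applies.

\emph{Case 2: Case 1 fails, but $i(\sigma,\tau)$ is odd for a facet $\sigma$ of $R'$.} The set $\sigma\cap f^{-1}(\tau)$ has odd cardinality and is contained in $\sigma\cap\Gamma_\tau$, which has even cardinality. Take $x_1$ in the former and $x_2$ in the difference. Then (b) and the second alternative of (c) hold.

\emph{Case 3: both cases fail.} Then $i(\sigma,\tau)$ is odd for some face $\sigma$ of $R'$ of dimension $j\le d-2$. Choose such a pair with $j$ maximal. If $\sigma\not\subseteq\Pi$, apply $(*)$. Otherwise let $\rho$ be the $(j+1)$-dimensional face of $R'$ that contains $\sigma$ and is not contained in $\Pi$. By maximality, the right side of \eqref{e:parity} is even. So another facet $\sigma'$ of $\rho$ has $i(\sigma',\tau)$ odd. As $\rho\cap\Pi=\sigma$, we have $\sigma'\not\subseteq\Pi$, and $(*)$ applies.
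\end{proof}

\subsection{Counting the marks}

\begin{lemma}\label{l:count}
The expectation of $\sum_{T\text{ marked}}\ell(T)^d$ is $\lec\cE(f)$.
\end{lemma}

\begin{proof}
Condition on $O$ and replace $f$ by $O^{-1}f$, so that target cubes are parallel to the axes. Fix $1\le j\le d-1$ and sets $I\subseteq\{1,\dots,d\}$, $J\subseteq\{1,\dots,n\}$ with $\#I=d-j$ and $\#J=j$. It suffices to count the marks for which $I$ and $J$ index the coordinates that are constant on $\sigma$ and $\tau$, respectively.

For dyadic $t$ and $(v,w)\in\R^I\times\R^J$, let
\begin{align*}
\Omega_t&=\{x\in[0,1]^d:Nf(x)\ge t/(8\sqrt d)\},\\
Z_t(v,w)&=\{x\in\Omega_t:x_I=v,\ f_J(x)=w\}.
\end{align*}
The Jacobian of $x\mapsto(x_I,f_J(x))$ is at most $|\nabla f|^j$. By the area formula,
\begin{equation}\label{e:area}
\iint\#Z_t(v,w)\,dv\,dw\le\int_{\Omega_t}|\nabla f|^j.
\end{equation}

For dyadic $s$, an \emph{$(s,t)$-cell} is the product of a dyadic cube of side $s$ in $\R^{I^c}$, translated by $b_{I^c}$, with a dyadic cube of side $4ts$ in $\R^{J^c}$, translated by $a_{J^c}$. Call a cell \emph{occupied} if it contains $(x_{I^c},f_{J^c}(x))$ for some $x\in Z_t(v,w)$. Let $m_{s,t}(v,w)$ be the number of occupied $(s,t)$-cells, and put
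\[
e_{s,t}=m_{s/4,t}-m_{s,t}.
\]
For fixed $t$ the cells are nested. So $e_{s,t}$ bounds the number of $(s,t)$-cells that contain two occupied $(s/4,t)$-cells. By telescoping,
\begin{equation}\label{e:telescope}
\sum_se_{s,t}(v,w)\le2\,\#Z_t(v,w).
\end{equation}

Suppose $T$ has side $\ell=ts$ and is marked by means of a box with longest side $s$. Then $x_1,x_2\in Z_t(v,w)$ for some $v\in b_I+\frac s2\Z^I$ and $w\in a_J+\ell\Z^J$. Here we used (a), and the fact that $f^{-1}(W_\tau)\subseteq[0,1]^d$. By (b), the two points occupy the same $(s,t)$-cell. By (c), they occupy different $(s/4,t)$-cells. The $(s,t)$-cell and $w$ determine $T$ up to boundedly many choices. So the number of these $T$ is $\lec\sum_{v,w}e_{s,t}(v,w)$, where $v$ and $w$ run over the two lattices.

The function $e_{s,t}$ depends on $a$ and $b$ only through $a_{J^c}$ and $b_{I^c}$. The lattices depend only on $b_I$ and $a_J$, and are uniformly translated. Averaging over $b_I$ and $a_J$, the contribution of these $T$ is at most a constant times
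\[
\frac{\ell^d}{s^{d-j}\ell^j}\iint e_{s,t}\,dv\,dw=t^{d-j}\iint e_{s,t}\,dv\,dw.
\]
Sum over $s$ using \eqref{e:telescope} and \eqref{e:area}, and then over $t$. Since $d-j\ge1$, the total is at most a constant times
\[
\sum_tt^{d-j}\int_{\Omega_t}|\nabla f|^j\lec\int_{[0,1]^d}(Nf)^{d-j}|\nabla f|^j\le\cE(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:thin}]
There are boundedly many thin cubes of each size with $|y_Q-y_0|\le\sqrt n\,\ell(Q)$, and they contribute $\lec\ell_0^d$. Let $Q$ be any other thin cube, of side $\ell\le\ell_0$. Let $T$ be the target cube of side $\ell$ containing $y_Q$. Then $T\subseteq B(y_Q,\sqrt n\,\ell)$, so $y_0\notin T$.

With probability $4^{-n}$ we have both $y_Q\in\frac12T$ and $3T\subseteq\widehat T$. Consider the planes of codimension $d-1$ spanned by faces of target cubes of side $\ell$. The expected number of them that belong to $\cW(y_Q,\ell)$ is
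\[
\binom n{d-1}\ell^{1-d}\mu_{d-1}(\cW(y_Q,\ell))\le2^nc_1=\tfrac12\,4^{-n}.
\]
By Lemma \ref{l:mark}, $T$ is marked with probability at least $\frac12 4^{-n}$. Each $T$ arises from boundedly many $Q$, so Lemma \ref{l:count} completes the proof.
\end{proof}

\section{From loops to planes: proof of Proposition \ref{p:good}}\label{s:planes}

\subsection{A rigidity lemma}

\begin{lemma}\label{l:rigid}
Let $X\subseteq\R^n$ be closed, and let $c,C>0$. Suppose that
\begin{enumerate}
\item $\cH^d(X\cap B(0,R))\le CR^d$ for all $R\ge1$;
\item for each $z\in X$, the set of $w\in G(n,n-d+1)$ such that $X\cap(z+w)$ contains a line through $z$ has measure at least $c$.
\end{enumerate}
Then $X$ is a finite union of $d$-planes.
\end{lemma}

\begin{proof}
Let $C_z$ be the union of the lines through $z$ that lie in $X$. It is a closed cone. Choose a plane $H$ of codimension $d$ meeting $B(z,1)$ at random, according to $\mu_d$. Almost surely $H$ and $z$ span a plane $z+w$. By rotation invariance $w$ is uniformly distributed. Given $w$, the probability that $H$ meets a prescribed diameter of $(z+w)\cap B(z,1)$ is a positive constant. So (2) and scaling give
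\begin{equation}\label{e:cone}
\cH^d(C_z\cap B(z,r))\gec\Fav(C_z\cap B(z,r))\gec cr^d\qquad(z\in X,\ r>0).
\end{equation}

By \eqref{e:cone} and the Besicovitch--Federer projection theorem \cite[Theorem 18.1]{Mat95}, the rectifiable part of $X$ has positive measure in every ball centered on $X$. At almost every point $z$ of that part, $X$ has an approximate tangent $d$-plane $P_z$ \cite[Theorems 15.19 and 6.2]{Mat95}. Such points are therefore dense in $X$. At such a point $\cH^d(C_z\setminus P_z)=0$, because $C_z\subseteq X$ is a cone with vertex $z$. By \eqref{e:cone},
\[
\liminf_{R\to\infty}R^{-d}\cH^d(X\cap P_z\cap B(0,R))\gec c.
\]
Distinct $d$-planes meet in null sets, so by (1) there are only finitely many planes $P_z$. By density, they cover $X$.

Let $P$ be one of them, and let $S$ be the union of the others. Let $X_P$ be the closure of the nonempty set $X\cap P\setminus S$. If $z\in X\cap P\setminus S$, a line of $C_z$ lies in one of the finitely many planes, and hence in $P$. It meets $S$ in a finite set. So $C_z\subseteq X_P$.

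Suppose $X_P\ne P$. Then there is a relatively open ball $D\subseteq P\setminus X_P$ with a boundary point $z_0\in X_P$. Let $z\to z_0$ within $X\cap P\setminus S$. The lines of $P$ through $z$ that avoid $D$ fill a subset of $B(z,1)$ whose measure tends to zero. This contradicts \eqref{e:cone}. Hence $P\subseteq X$.
\end{proof}

\subsection{Regular cubes are good}

Suppose $Q$ is not thin, $y\in E\cap Q$ and $r=\ell(Q)$. Each $W\in\cW(y,r)$ contains an arc in $E\cap B(y,2\sqrt n\,r)$ whose endpoints are $r/2$ apart. The hyperplanes of $W$ that meet this arc have $\nu_W$-measure $\gec r$. By \eqref{e:flag},
\begin{equation}\label{e:fav}
\Fav(E\cap B(y,2\sqrt n\,r))\gec r^d.
\end{equation}

\begin{definition}
A cube $Q\in\Delta$ of side $\ell$ is \emph{$K$-regular} if:
\begin{enumerate}[(R1)]
\item no $Q'\in\Delta$ with $Q'\cap KQ\ne\emptyset$ and $\ell/K\le\ell(Q')\le\ell$ is thin;
\item $\mu_{d-1}(\{W:\text{some loop in $W$ is $K$-bent at }Q\})\le\ell^{d-1}/K$;
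\item $\mu_d(\{H:\diam(E\cap H\cap KQ)\ge\ell/K\})\le\ell^d/K$.
\end{enumerate}
\end{definition}

Proposition \ref{p:thin} bounds the sum of $\ell(Q)^d$ over the cubes that violate (R1). For (R2), sum Lemma \ref{l:bent} over the loops in $W$, integrate in $W$ and use \eqref{e:coarea}. For (R3), apply Lemma \ref{l:pairs} to $E\cap H$, integrate in $H$ and use \eqref{e:coarea}. We obtain
\begin{equation}\label{e:irregular}
\sum\{\ell(Q)^d:Q\text{ is not $K$-regular},\ \ell(Q)\le\ell_0\}\lec_K\ell_0^d+\cE(f).
\end{equation}

\begin{lemma}\label{l:regular}
There is $c_2=c_2(n)\in(0,1]$ such that for each $\eta>0$ there is $K=K(n,\eta)$ for which every $K$-regular cube is $\eta$-good.
\end{lemma}

\begin{proof}
Take $K\ge4\sqrt n$. Given $y\in E\cap Q$, apply (R1) and \eqref{e:fav} to the largest dyadic cube containing $y$ of side at most $\ell(Q)/(2\sqrt n)$. This gives \eqref{e:content} and fixes $c_2$.

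Suppose no $K$ guarantees \eqref{e:planar}. Then there are $K_m\to\infty$, maps $f_m$ with images $E_m$, and $K_m$-regular cubes $Q_m$ with points $y_m\in E_m\cap Q_m$ at which it fails. Translate and dilate the sets, together with the grids, so that $y_m=0$ and $\ell(Q_m)=1$. Along a subsequence, the functions $\dist(\cdot,E_m)$ converge locally uniformly to $\dist(\cdot,X)$ for a closed set $X\ni0$.

We check that $X$ satisfies the hypotheses of Lemma \ref{l:rigid}. It then contains a $d$-plane through $0$. This plane satisfies \eqref{e:planar} for large $m$, which is a contradiction.

\emph{Hypothesis (1).} Let $r\le1$ be dyadic, and let $z_1,\dots,z_k\in X\cap B(0,R)$ be $10\sqrt n\,r$-separated. For large $m$, (R1) and \eqref{e:fav} show that the planes $H$ meeting $E_m\cap B(z_i,3\sqrt n\,r)$ have $\mu_d$-measure $\gec r^d$. By (R3), the planes that do so for two values of $i$ have measure at most $1/K_m$. All these planes meet $B(0,R+3\sqrt n)$. Letting $m\to\infty$ gives $kr^d\lec R^d$. Letting $r\to0$ gives (1).

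\emph{Hypothesis (2).} Let $z\in X$ and choose $z_m\in E_m$ with $z_m\to z$. Choose dyadic $r_m\to0$ so slowly that $r_m\ge1/K_m$ and $c_1r_m^{d-1}\ge2/K_m$ for large $m$. By (R1) and (R2), the planes of $\cW(z_m,r_m)$ in which no loop is $K_m$-bent at $Q_m$ have measure at least $c_1r_m^{d-1}/2$. They all meet $B(z_m,\sqrt n\,r_m)$. So their directions include a measurable set $G_m\subseteq G(n,n-d+1)$ of measure at least $c(n)>0$.

For $w\in G_m$, the definition of bent gives a line $L$ parallel to $w$, through a point $z'\in B(z_m,\sqrt n\,r_m)$, with
\[
L\cap B(z',K_m)\subseteq B(E_m,1/K_m).
\]
The set of $w$ that belong to infinitely many $G_m$ has measure at least $c(n)$. For such $w$, a subsequence of these lines converges to a line through $z$ in $X\cap(z+w)$.
\end{proof}

\subsection{Removing smoothness}\label{s:limit}

\begin{proof}[Proof of Proposition \ref{p:good}]
Now $f:[0,1]^d\to\R^n$ is any continuous map with $\cE(f)<\infty$. For each cube $I\subseteq[0,1]^d$ we have $\diam f(I)\le2\sqrt d\,\ell(I)\inf_INf$. Therefore
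\begin{equation}\label{e:osc}
(\diam f([0,1]^d))^d+\cH^d(f([0,1]^d))\lec\cE(f).
\end{equation}

Extend $f$ to $\R^d$ by repeated reflection. The extension is $f\circ\varphi$, where $\varphi:\R^d\to[0,1]^d$ is $1$-Lipschitz and is an isometry on each unit lattice cube. Let $y_0=f(0)$, and let $\chi$ be a Lipschitz cutoff equal to $1$ on $[0,1]^d$ and to $0$ off $[-1,2]^d$. Then
\[
N\big(y_0+\chi\,(f\circ\varphi-y_0)\big)\lec(Nf)\circ\varphi+\diam f([0,1]^d).
\]
Rescale the domain. We obtain $h:\R^d\to\R^n$, equal to $y_0$ off $[\frac14,\frac34]^d$, with $\int_{[-1,2]^d}(Nh)^d\lec\cE(f)$. Its image $\Sigma$ contains that of $f$. By \eqref{e:osc} for $h$, only the sum over cubes remains to be bounded.

Let $h_k=h*\phi_k$, where $\phi_k\ge0$ are standard mollifiers. Then $Nh_k\le(Nh)*\phi_k$, so $\cE(h_k)\lec\cE(f)$. The images $\Sigma_k$ of $h_k$ converge to $\Sigma$ in the Hausdorff metric. By \eqref{e:irregular} and Lemma \ref{l:regular}, the cubes of side at most $\ell_\Sigma$ that are not $\eta$-good for $\Sigma_k$ satisfy $\sum\ell(Q)^d\lec_\eta\cE(f)$, uniformly in $k$.

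Let $y_k\in\Sigma_k$ converge to $y$, and fix $r$. If \eqref{e:planar} and \eqref{e:content} hold for $\Sigma_k$ in $B(y_k,r)$ for infinitely many $k$, then they hold for $\Sigma$ in $B(y,r)$. For \eqref{e:planar}, take a limit of the planes. For \eqref{e:content}, note that an open cover of $\Sigma\cap B(y,r)$ covers $\Sigma_k\cap B(y_k,r)$ for large $k$.

So if $Q$ is not $\eta$-good for $\Sigma$, then for all large $k$ either $Q$ or an adjacent cube of the same size is not $\eta$-good for $\Sigma_k$. The sum of $\ell(Q)^d$ over any finite family of such $Q\in\Delta(\Sigma)$ is therefore $\lec_\eta\cE(f)$.
\end{proof}

\section{Adding stars: proofs of Propositions \ref{p:complete} and \ref{p:reif}}\label{s:stars}

\begin{proof}[Proof of Proposition \ref{p:complete}]
Write $F=E_\cB$, and note that $\diam F\le3A\ell_E$. Let $0<r\le\diam F$.

First let $y\in E$. If $r\le4\ell_E$, then \eqref{e:lowerB} gives $\cH^d_\infty(F\cap B(y,r))\ge4^{-d}cr^d$. If $r>4\ell_E$, a star of radius $A\ell_E$ meets $B(y,r)$ in a set containing a disc of radius $r/3$, and the same bound holds. Next let $y$ lie on a disc of radius $\rho$ centered at $e\in E$. If $r\le2\rho$, then $B(y,r)$ contains a subdisc of radius $r/2$. Otherwise it contains $B(e,r/2)$. So $F$ is $(8^{-d}c,d)$-lower content regular.

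We now apply Theorem \ref{t:AV}. For $R\in\Delta(F)$, let $r$ be the least dyadic number with $r\ge10\sqrt n\,\ell(R)$. Discard $R$ if
\begin{itemize}
\item $r>\ell_E$, or
\item $4R$ meets a cube of $\cB$ of side $r$, or
\item $3R$ meets the boundary sphere of an added disc of radius at least $\eta r$.
\end{itemize}
The first two kinds contribute $\lec\|\cB\|$ to $\sum\ell(R)^d$. For the third, a disc of radius $\rho$ contributes at most a constant times
\[
\sum_{\text{dyadic }\ell\le\rho/\eta}\ell^d(1+\rho/\ell)^{d-1}\lec_\eta\rho^d.
\]
So the discarded cubes contribute $\lec_\eta\|\cB\|$ in all.

Suppose $R$ is not discarded. Through each $y\in E\cap4R$ there is a plane $P_y$ with $P_y\cap B(y,r)\subseteq B(E,\eta r)$, and $3R\subseteq B(y,r)$. Let $U$ be the union of these planes and of the planes of the added discs of radius at least $\eta r$ that meet $3R$. Each plane of the second kind agrees with its disc inside $3R$. Hence $U\cap3R\subseteq B(F,\eta r)$.

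Conversely, a point of $F\cap3R$ lies in $U$ or on a disc of radius less than $\eta r$. For small $\eta$, the center of such a disc is in $E\cap4R\subseteq U$. Thus $d_{3R}(F,U)\lec\eta$. Choose $\eta$ so that this is less than $\ve_1(n,8^{-d}c)$. Theorem \ref{t:AV}, \eqref{e:measEB} and $\ell_E^d\le\|\cB\|$ complete the proof.
\end{proof}

The next proof uses Reifenberg's iteration of projections \cite{Rei60}. We also need a property of stars. By the Cauchy--Binet formula, the orthogonal projection $\pi_P$ onto a $d$-plane $P$ has Jacobian at least $2^{-n}$ on some coordinate $d$-plane. Its singular values there are at most $1$, so each is at least $2^{-n}$. Hence
\begin{equation}\label{e:star}
\pi_P(X(e,\rho))\supseteq\pi_P(B(e,2^{-n}\rho)).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:reif}]
For $Q\in\Delta(E)\setminus\cB$, choose a $d$-plane $P_Q$, with projection $\pi_Q$, such that
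\[
E\cap3Q\subseteq B(P_Q,\delta\ell(Q)),\qquad P_Q\cap3Q\subseteq B(E,\delta\ell(Q)).
\]
For $y\in E\cap Q$, let $P$ be the plane through $y$ parallel to $P_Q$. Contract a point of $P\cap B(y,\ell(Q))$ toward $y$ by the factor $1-2\delta$ and then apply $\pi_Q$. This moves it by at most $3\delta\ell(Q)$ into $P_Q\cap3Q$. So $Q$ is $4\delta$-planar.

Fix $y\in E$ and a dyadic $r\le\ell_E$. We may assume that
\begin{equation}\label{e:nostar}
\text{every added star centered in $B(y,r/2)$ has radius less than $r/2$,}
\end{equation}
since otherwise \eqref{e:lowerB} is clear. In particular, the cube $Q\ni y$ of side $r$ is not in $\cB$. Let $P$ be as above and put $D=P\cap B(y,r/8)$. Then $D\subseteq B(E,2\delta r)$.

Put $r_k=2^{-k}r$. For the cubes $R\in\Delta(E)$ of side $r_k$, choose continuous $\theta_R\ge0$ vanishing off $2R$, whose sum is at most $1$ everywhere and equals $1$ on $B(E,r_k/8)$. Define
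\[
\psi_k(z)=z+\sum_{R\notin\cB,\ \ell(R)=r_k}\theta_R(z)(\pi_R(z)-z).
\]
Then $|\psi_k(z)-z|\le3\sqrt n\,r_k$ everywhere. For $z_0\in D$, put $z_{k+1}=\psi_k(z_k)$. The limit $\phi(z_0)=\lim z_k$ is a continuous function of $z_0$. We say the orbit \emph{stops} at the first $k$ for which $z_k\in2R$ for some $R\in\cB$ of side $r_k$.

Suppose the orbit has not stopped by step $k$ and $\dist(z_k,E)\le6\delta r_k$. Let $R,R'$ be cubes with $\theta_R(z_k),\theta_{R'}(z_k)>0$. Then $|\pi_R(z_k)-z_k|\le7\delta r_k$. So $\pi_R(z_k)$ lies in $3R$ and is within $\delta r_k$ of a point of $E$. That point lies in $3R'$, so $\pi_R(z_k)$ is within $2\delta r_k$ of $P_{R'}$. By convexity the same holds for $z_{k+1}$. Hence
\[
|z_{k+1}-z_k|\le7\delta r_k,\qquad\dist(z_{k+1},E)\le3\delta r_k=6\delta r_{k+1}.
\]
If the orbit never stops, it follows that $\phi(z_0)\in E$ and $|\phi(z_0)-z_0|\le14\delta r$.

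Suppose it stops at step $k$ because of $R\in\cB$. Then $|z_k-z_0|\le14\delta r$, and $z_k$ is within $r_k/4$ of some $e\in Y_R$. So $e\in B(y,r/2)$. By \eqref{e:nostar}, $Ar_k<r/2$ and $X(e,Ar_k)\subseteq B(y,r)$. The remaining steps have total length at most $6\sqrt n\,r_k$. Thus
\[
|\phi(z_0)-e|\le7\sqrt n\,r_k\le2^{-n}Ar_k,\qquad|\phi(z_0)-z_0|\le14\delta r+3\sqrt n\,r/A.
\]
By \eqref{e:star}, $\pi_P(\phi(z_0))\in\pi_P(X(e,Ar_k))$.

In both cases $\pi_P(\phi(z_0))\in\pi_P(E_\cB\cap B(y,r))$ and $|\pi_P(\phi(z_0))-z_0|\le r/16$. By Brouwer's theorem, $\pi_P(\phi(D))$ contains $P\cap B(y,r/16)$. Projections do not increase content, so $\cH^d_\infty(E_\cB\cap B(y,r))\ge(r/8)^d$.
\end{proof}

\section{The parametrization: proof of Proposition \ref{p:param}}\label{s:param}

\begin{lemma}\label{l:glue}
Suppose each vertex $v$ of a countable rooted tree carries a closed cube $D_v\subseteq\R^d$, a number $\ell_v>0$, a point $p_v\in\R^n$ and a map $h_v:\R^d\to\R^n$. Put $\lambda_v=\ell_v/\ell(D_v)$. Assume the following, for some constant $C$.
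\begin{enumerate}
\item The root carries $[0,1]^d$. The cubes of the children of $v$ are disjoint and lie in $\frac12D_v$.
\item $h_v$ is $C\lambda_v$-Lipschitz and equals $p_v$ off $\frac12D_v$.
\item If $w$ is a child of $v$, then $h_v=p_w$ on $D_w$ and $\ell_w\le C\lambda_v\ell(D_w)$.
\item If $u$ is $v$ or a descendant of $v$, then $|h_u-p_v|\le C\ell_v$.
\item Only finitely many $\ell_v$ exceed any given positive number.
\end{enumerate}
Then there is a continuous $f:[0,1]^d\to\R^n$ whose image contains every $h_v(\R^d)$, with
\[
Nf(x)\lec_C\sup\{\lambda_v:x\in D_v\}.
\]
In particular, $\cE(f)\lec_C\sum_v\lambda_v^d|D_v|=\sum_v\ell_v^d$.
\end{lemma}

\begin{proof}
Let $F_v=\sum_u(h_u-p_u)$, where $u$ runs over $v$ and its descendants. At a point $x\in D_v$, only the chain of $u$ with $x\in D_u$ contributes. By (3), the partial sums along this chain equal $h_u(x)-p_v$. By (4) and (5), the series converges and $|F_v|\le C\ell_v$. Also $F_v=0$ off $\frac12D_v$.

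Put $f=p_o+F_o$, where $o$ is the root. If we truncate the series to a finite subtree containing all $v$ with $\ell_v>\delta$, the error is at most $C\delta$. So $f$ is continuous. On $D_v$ it agrees with $h_v$ outside the cubes $D_w$ of the children, and it equals $p_w$ on $\partial D_w$. Hence its image contains $h_v(\R^d)$.

Given $x\ne y$, let $v$ be the deepest vertex with $x,y\in D_v$. Then
\[
f(x)-f(y)=h_v(x)-h_v(y)+\sum_{w\text{ child of }v}(F_w(x)-F_w(y)).
\]
At most one $F_w(x)$ is nonzero. For that $w$ we have $x\in\frac12D_w$ and $y\notin D_w$. So $|x-y|\ge\ell(D_w)/4$, and (3) gives $|F_w(x)|\lec_C\lambda_v|x-y|$. The same holds with $x$ and $y$ exchanged. Thus $|f(x)-f(y)|\lec_C\lambda_v|x-y|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:param}]
Assume $\beta(Q_0)<\infty$. Constants may depend on $c$. Take the families $S$ and maps $g_S$ of Theorem \ref{t:corona}, and write $\ell_S=\ell(Q(S))$. For $Q\in S$, choose $u_Q\in\R^d$ with $\dist(g_S(u_Q),Q)\lec\ell(Q)$. Since $g_S$ is bi-Lipschitz, these points lie in a half-open cube $I_S$ with $\ell_S\le\ell(I_S)\lec\ell_S$.

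Say that $S'$ \emph{follows} $S$ if the parent $Q$ of $Q(S')$ belongs to $S$. In that case, let $I(S')$ be the dyadic subcube of $I_S$ that contains $u_Q$ and has side in $(\ell_{S'}/2,\ell_{S'}]$. Both $g_S(I(S'))$ and $g_{S'}(I_{S'})$ lie within $C\ell_{S'}$ of $Q(S')$. Centers of cubes of one generation are separated, so a given subcube of $I_S$ equals $I(S')$ for boundedly many $S'$.

\emph{The tree.} The vertices are the pairs $v=(S,I)$, where $I=I_S$ or $I=I(S')$ for some $S'$ following $S$. Let $\ell_v=\ell(I)$, and let $p_v$ be the image under $g_S$ of the center of $I$. Then
\[
\sum_v\ell_v^d\lec\sum_S\ell_S^d\lec\beta(Q_0),
\]
which gives condition (5) of Lemma \ref{l:glue}. The \emph{inner children} of $(S,I)$ are the vertices $(S,I')$ that are maximal subject to $I'\subsetneq I$. Its \emph{outer children} are the vertices $(S',I_{S'})$ such that $S'$ follows $S$ and $I(S')=I$. There are boundedly many outer children $w$, and each has $\ell_w\sim\ell_v$. The root is $(S,I_S)$ with $Q(S)=Q_0$.

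A descendant $u$ of $v=(S,I)$ has one of two forms. Either $u=(S,I')$ with $I'\subseteq I$, or $u=(S'',I'')$ with $Q(S'')\subseteq Q(S')$ for some $S'$ that follows $S$ and has $I(S')\subseteq I$. In both cases
\begin{equation}\label{e:desc}
\ell_u+|p_u-p_v|\lec\ell_v.
\end{equation}

\emph{The maps.} Fix $v=(S,I)$. For an inner child $w=(S,I')$, let $J_w$ be the closure of $\frac12I'$. If $z$ is the center of $I'$, put
\[
\kappa(x)=z+\Big(2-\frac{\ell(I')}{2\|x-z\|_\infty}\Big)_+(x-z)\qquad(x\in I').
\]
Put $\kappa(x)=x$ on the rest of $I$. On each $I'$, the map $\kappa$ is uniformly Lipschitz, is onto $I'$, fixes the boundary, and sends $J_w$ to $z$. So $\kappa:I\to I$ is onto and $C$-Lipschitz.

For the outer children $w$, choose closed cubes $J_w\subseteq4I\setminus2I$ whose sides and mutual distances are $\sim\ell_v$. Define $G_v$ to be $g_S\circ\kappa$ on $I$, to be $p_w$ on $J_w$ for each outer child $w$, and to be $p_v$ off $5I$. By \eqref{e:desc}, $G_v$ is $C$-Lipschitz. Extend it to $\R^d$ by Kirszbraun's theorem. For every child $w$, inner or outer, $G_v=p_w$ on $J_w$ and $\ell(J_w)\sim\ell_w$.

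Give the root the cube $[0,1]^d$. Once $D_v$ is known, let $\phi_v$ be the translation and dilation that takes $D_v$ onto the closure of $10I$. Put $h_v=G_v\circ\phi_v$, and put $D_w=\phi_v^{-1}(J_w)$ for each child $w$. Conditions (1)--(3) of Lemma \ref{l:glue} hold by construction, and (4) follows from \eqref{e:desc}.

We obtain $f$ with $\cE(f)\lec\beta(Q_0)$. Its image is compact and contains every $g_S(I_S)$. So it comes within $C\ell(Q)$ of every cube $Q\subseteq Q_0$, and therefore contains $Q_0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:pairs}]
Choose maximal $2^{-k}$-separated subsets $Z_k$ of $Z$, for $k\in\Z$, with $Z_k\subseteq Z_{k+1}$. Suppose $Q$ has side $\ell$, and two points of $Z\cap KQ$ are at least $\ell/K$ apart. Choose $k$ with $\ell/(8K)<2^{-k}\le\ell/(4K)$. The points of $Z_k$ nearest to these two are distinct and lie in $(K+1)Q$. They cannot both belong to $Z_{k'}$ when $2^{-k'}>(K+1)\sqrt n\,\ell$. So some point of $Z\cap(K+1)Q$ first enters the nets at a scale $\sim_K\ell$. Each point of $Z$ does this for $\lec_K1$ cubes.
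\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bent}]
Parametrize $\gamma$ by the circle $S^1$. Suppose it is bent at a cube $Q$ of side $\ell$, and let $z$ be as in the definition. There are $\lec_K1$ such cubes with $\diam\Gamma\le8K\ell$, and each has $\ell\le K\length(\gamma)$. So assume $\diam\Gamma>8K\ell$. Then $\gamma$ has a subarc through $z$, contained in $B(z,2K\ell)$, whose endpoints $a,b$ lie on the boundary of this ball. Put $\delta=\ell/(2K)$.

Suppose the subarc lay in $B([a,b],\delta)$. Its projection onto the line through $a$ and $b$ covers $[a,b]$, so $[a,b]\subseteq B(\Gamma,\delta)$. The parallel line $L$ through $z$ would then satisfy $L\cap B(z,K\ell)\subseteq B(\Gamma,2\delta)$, contrary to the choice of $z$. So the subarc has a point $q$ with $\dist(q,[a,b])>\delta$.

The hyperplanes $H$ of $W$ that separate $W\cap B(q,\delta/2)$ from $[a,b]$ have $\nu_W$-measure $\gec_K\ell$. For each of them, some component of $S^1\setminus\gamma^{-1}(H)$ has an image that lies in $B(z,2K\ell)$ and has diameter at least $\delta/2$. For fixed $H$, a given component arises in this way from $\lec_K1$ cubes. If $\gamma$ meets $H$, there are at most $\#\gamma^{-1}(H)$ components. By Crofton's formula,
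\[
\sum_Q\ell(Q)\lec_K\int\#\gamma^{-1}(H)\,d\nu_W(H)\le\length(\gamma).\qedhere
\]
\end{proof}

\end{document}
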